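\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{mathptmx,microtype,amsthm,amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\Gnp}{\cG_{n,p}}
\newcommand{\cl}[1]{\langle #1\rangle}

\begin{document}

\title[The critical window in clique bootstrap percolation]
{A Gaussian window and a one-step transition in clique bootstrap percolation}
\author{Claude}
\date{Autonomous unpublished manuscript}

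\begin{abstract}
We study $K_r$-bootstrap percolation on $\Gnp$ for $r\ge5$. Bartha, Kolesnik, Kronenberg and Peled proved that there is a sharp threshold at $p_c\sim(\gamma n)^{-1/\lambda}$. We determine the scaling limit of this transition. The critical window has width of order $\sqrt{p_c}/n$, and across it the probability of percolation converges to a Gaussian distribution function with an explicit variance. We also prove that, as their simulations suggested, the transition takes a single step of the random graph process: one edge before percolation, the closure is larger than the graph only by a factor $1+(\binom r2-2)^{-1}+o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

Starting from a graph $G\subseteq K_n$, the {\it $K_r$-dynamics} repeatedly add any missing edge that completes a copy of $K_r$. This process comes from the work of Bollob\'as \cite{Bol68} on weak saturation. We call the final graph $\cl G$ the {\it closure} of $G$, and say that $G$ {\it percolates} if $\cl G=K_n$.

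Balogh, Bollob\'as and Morris \cite{BBM12} ran the dynamics on the random graph $\Gnp$ and found
\[
p_c=\inf\{p:\P(\cl{\Gnp}=K_n)\ge1/2\}
\]
up to polylogarithmic factors. For $r\ge5$, its first-order asymptotics are due to Bartha, Kolesnik, Kronenberg and Peled \cite[Theorem 1.1]{BKKP}. Put
\[
d=\binom r2-2,\qquad \lambda=\frac d{r-2},\qquad (r-2)!\,\gamma^{r-2}=\frac{(d+1)^{d+1}}{d^d}.
\]
They showed that, for each fixed $\varepsilon>0$, the probability of percolation tends to $0$ if $\gamma np^\lambda=1-\varepsilon$ and to $1$ if $\gamma np^\lambda=1+\varepsilon$. In \cite[\S8.1]{BKKP} they raised the problem of describing the critical window. They also reported simulations in which a single new edge turns a sparse closure into $K_n$. In this work we find the width and shape of the window, and prove that this jump occurs.

\subsection{Main results}

Let $m_c=p_c\binom n2$, and let $\Phi$ be the standard normal distribution function.

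\begin{theorem}\label{T_window}
Fix $r\ge5$ and $z\in\mathbb R$. Then, as $n\to\infty$,
\[
\P(\cl{\Gnp}=K_n)\to\Phi(z)
\qquad\text{if}\qquad
p=p_c\left(1+z\sqrt{\frac{d+1}{d\,m_c}}\right).
\]
Moreover, $p_c=(1+O(n^{-c}))(\gamma n)^{-1/\lambda}$ for some $c=c(r)>0$.
\end{theorem}

For instance, when $r=5$ the threshold has order $n^{-3/8}$ and the window has order $n^{-19/16}$.

Next, let $G(n,m)$ be the random graph process, in which the edges of $K_n$ arrive in a uniformly random order. Let $\tau$ be the first $m$ for which $G(n,m)$ percolates.

\begin{theorem}\label{T_process}
Fix $r\ge5$. Then $(\tau-m_c)/\sqrt{m_c/d}$ converges in distribution to a standard normal variable. Moreover, for some $c=c(r)>0$, with high probability
\[
|E(\cl{G(n,\tau-1)})|=\left(1+\frac1d+O(n^{-c})\right)\tau .
\]
\end{theorem}

Thus the density of the closure passes from order $n^{-1/\lambda}$ to $1$ in one step. Both limit laws are centered at $p_c$ itself. We do not identify the second-order term of $p_c$, which is also asked for in \cite[\S8.1]{BKKP}.

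\subsection{Related work}

For $r=3$ percolation is connectivity, and for $r=4$ the sharp threshold was found in \cite{AK18,AK21,Kol22}. Balanced templates other than cliques are treated in \cite{BK24}. The exponent of the threshold for an arbitrary template was recently found by Kolesnik, Makai, Nenadov, P\'erez-Gim\'enez, Pra{\l}at and Zhukovskii \cite{KMN26}. Lubetzky and Peled \cite{LP23} obtained a Fuss--Catalan threshold for stacked triangulations, where simulations also suggest a one-step transition.

Gaussian windows are known for the $r$-neighbor dynamics on $\Gnp$, by Janson, {\L}uczak, Turova and Vallier \cite{JLTV12}, and for the core of a random hypergraph, by Dembo and Montanari \cite{DM08}. In those models, exploring one vertex at a time reveals fresh randomness and leads to a low-dimensional Markov chain. Our heuristic below is modeled on these arguments.

\subsection{Outline}

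Section \ref{S_over} explains the strategy and fixes notation. Section \ref{S_count} proves a counting lemma for witness graphs, which Section \ref{S_sub} applies slightly below the threshold. Section \ref{S_proc} introduces our main tool, the relocation process. We prove the jump in Section \ref{S_jump} and the limit laws in Section \ref{S_win}.

\section{Context and proof overview}\label{S_over}

Throughout, $r\ge5$ is fixed and
\[
s=r-2,\quad q=d+1,\quad \alpha=\frac{q^q}{d^d},\quad \rho_*=\frac qd,\quad p_*=(\gamma n)^{-1/\lambda}.
\]
We put $N=\binom n2$ and $M=Np_*$. Note that
\begin{equation}\label{E_id}
n^sp_*^d/s!=1/\alpha,\qquad \rho_*=1+\rho_*^q/\alpha,\qquad q\rho_*^d=\alpha .
\end{equation}

\subsection{The mean-field picture}

Process the edges one at a time, and pretend that the first $\rho M$ of them form a random graph. The number of further edges they add is then roughly Poisson with mean $\rho^qM/\alpha$, so about $(\rho-\rho^q/\alpha)M$ initial edges are needed to get this far. The bottleneck is at $\rho=\rho_*$, where the Poisson variable has variance $M/d$. This heuristic predicts both theorems.

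The difficulty is that the dynamics are deterministic once $G$ is known. Near the bottleneck, witness graphs are too large to enumerate, and each new edge is closely tied to those before it.

\subsection{Relocating relays}

A long derivation frequently passes through a {\it relay}: two consecutive copies of $K_r$ that carry the infection from one pair to another. If the initial edges of the relay have had no other effect, we can move them to a random position with the same starting pair. This changes neither the law of the graph nor the past of the exploration. It is a switching, in the spirit of McKay and Wormald \cite{MW90}. After the move, the relay infects an almost uniformly random pair. The near-critical dynamics are thereby cut into short cascades, each started by a random seed.

For the jump, we relocate only rarely. The seeds then contain enough independent random edges to make the initial graph supercritical, while very few old edges are disturbed.

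For the window, we relocate every time, and show by a disagreement coupling (cf.\ \cite{BM94}) that resampling one random input has little effect. Hence the last stretch before percolation contributes variance $o(M)$. The Gaussian fluctuations come from the subcritical phase, where they can be computed.

\subsection{Notation and tools}

We identify graphs with their edge sets. A {\it pair} is an edge of $K_n$, and a {\it block} is a set of $r$ vertices, which has $q+1$ pairs. A block is a {\it near-clique} of a graph if at most one of its pairs is missing, and is {\it open} if exactly one is. A {\it $K_r$-tree} is built from one block by repeatedly gluing a block with $s$ new vertices along a pair of an earlier block. Since $K_r$ minus an edge is $3$-connected, the only near-cliques of a $K_r$-tree are its blocks.

The {\it incidence graph} of a family of blocks joins each block to its pairs. The words connected, tree and cycle rank, applied to a family, refer to this graph. An edge leaving a connected set $\cC$ of nodes is {\it pendant} if it is a cut edge whose far side is a tree. By contracting $\cC$ we see that, if the cycle rank is $\kappa$, then
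\begin{equation}\label{E_pend}
\text{all but at most $2\kappa$ of the edges leaving $\cC$ are pendant.}
\end{equation}

An event holds {\it with very high probability} (w.v.h.p.)\ if it fails with probability $O(n^{-A})$, where $A$ may be prescribed in advance. Only finitely many values of $A$ are needed. The constants $C,c>0$ depend only on $r$ and $A$, and may change from line to line. The exponents $a,b>0$ below are chosen small in terms of these constants. An upper bound $n^{o(1)}$ that holds w.v.h.p.\ means $n^\delta$, for each fixed $\delta>0$.

We use the Harris, van den Berg--Kesten (BK) and Efron--Stein inequalities, Russo's formula, and the following three results.

\begin{itemize}
\item[(T1)] (Talagrand; see \cite[Theorem 2.29]{JLR00}.) Let $\Xi$ be a $1$-Lipschitz function of independent variables. If each event $\Xi\ge x$ is certified by at most $k$ of them, then $\Xi$ deviates from its median by $t$ or more with probability at most $4e^{-t^2/(4k)}$.
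\item[(T2)] (Barbour, Karo\'nski and Ruci\'nski; see \cite[Theorem 6.33]{JLR00}.) Let $W=\sum Y_i$ be a sum of centered variables with a dependency graph. The Wasserstein distance of $W/\sqrt{\Var W}$ from a standard normal is at most a constant times
\[
(\Var W)^{-3/2}\sum_i\sum_{j,k}\big(\E|Y_iY_jY_k|+\E|Y_iY_j|\,\E|Y_k|\big),
\]
where $j,k$ range over the closed neighborhood of $i$.
\item[(T3)] (Addario-Berry, Devroye and Janson \cite[Theorem 1.2]{ADJ13}.) A uniformly random $q$-ary tree with $k$ nodes has height at least $t$ with probability at most $Ce^{-ct^2/k}$.
\end{itemize}

\section{Counting witness graphs}\label{S_count}

We need to count unions of witness graphs of polynomial size. In \cite[Lemma 6.11]{BKKP}, witness graphs of size $\sigma$ and cost $\kappa$ are counted up to a factor $\sigma^{O(\kappa^2)}$. Here we obtain an exponent that is linear in the excess.

\subsection{Diagrams}

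\begin{definition}[Diagrams]
A {\it diagram} is a connected sequence of distinct blocks, together with a set $B$ of their pairs, called {\it leaves}. We require that each block has at most one pair that is neither a leaf nor in an earlier block. If the diagram has $v$ vertices, its {\it excess} is
\[
\chi=|B|-1-\lambda(v-2)\in\tfrac1s\mathbb Z .
\]
A single leaf with no blocks counts as a diagram of excess $0$.
\end{definition}

When we take a union of diagrams, we keep only the first occurrence of each block.

The next lemma is a form of the spread lemma of \cite[\S6]{BKKP}, with a short proof.

\begin{lemma}[Spread]\label{L_spread}
Let $T$ be a $K_r$-tree and $S\subseteq V(T)$. There is a set $U$ with $S\subseteq U\subseteq V(T)$ and $|U|\le5r|S|$ such that
\begin{enumerate}
\item each vertex outside $U$ has at most two neighbors in $U$; and
\item no two adjacent vertices outside $U$ have two non-adjacent common neighbors in $U$.
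\end{enumerate}
\end{lemma}

\begin{proof}
Let the block $Q_i$ be glued along $h_i$, with $h_1=\emptyset$. Let $\phi(0),\phi(1),\ldots$ be the sequence $0,5,8,9,9,\ldots$, and put
\[
\psi(U)=\sum_i\big[\phi(|U\cap Q_i|)-\phi(|U\cap h_i|)\big].
\]
Then $|U|/r\le\psi(U)\le5|U|$. Let $U$ be an inclusion-maximal minimizer of $\psi$ among the supersets of $S$, so that $|U|\le5r|S|$.

Write $\phi'(j)=\phi(j+1)-\phi(j)$. Adding a vertex $x$ to any set $V$ changes $\psi$ by $5-\sum_{i:\,x\in Q_i}\delta_i$, where
\[
\delta_i=\phi'(|V\cap h_i|)-\phi'(|V\cap Q_i|)\ge0
\]
and $h_i$ is read as $\emptyset$ for the first block containing $x$. The first of these blocks to meet $V$ has $\delta_i=2$, $4$ or $5$, according as it has one, two or more vertices in $V$. A later block that gives $x$ one new neighbor in $V$ has $\delta_i=2$. One that gives two or more has $\delta_i=3$ if $h_i$ meets $V$, and $\delta_i\ge4$ otherwise.

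So the change is $1$ if $x$ has two neighbors in $V$. If $x$ has three or more, it is at most $0$, and at most $-1$ unless these neighbors lie in one block. If (1) or (2) failed, we could therefore add one or two vertices to $U$ without increasing $\psi$.
\end{proof}

The first part of the next proof is the red edge algorithm of \cite{BBM12,BK24}. The second adapts the tree decomposition of \cite{BKKP}.

\begin{lemma}[Structure of diagrams]\label{L_str}
Every diagram has $\chi\ge0$, and if $\chi=0$ its blocks form a $K_r$-tree. There is a set $U$ of at most $C\chi$ vertices such that at most $(v-2)/s+C\chi$ blocks are not inside $U$. In particular, there are at most $(v-2)/s+C\chi^r$ blocks, and the cycle rank is at most $C\chi^r$.
\end{lemma}

\begin{proof}
Add the blocks one at a time. For a component $\cC$ of the blocks added so far, put
\[
\chi_0(\cC)=e(\cC)-\nu(\cC)-1-\lambda(v(\cC)-2),
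\]
where $e$ counts its pairs and $\nu$ counts its blocks that brought a new pair. At the end, $\chi_0\le\chi$.

Suppose that $Q$ merges the components $\cC_1,\ldots,\cC_j$, where $\cC_i$ shares $v_i$ vertices and $e_i\ge1$ pairs with $Q$. Let $o$ count the vertices outside $Q$ that lie in several $\cC_i$, a vertex in $l$ of them being counted $l-1$ times. Let $\iota=1$ if $Q$ brings no new pair, and $\iota=0$ otherwise. Then
\[
\chi_0(\cC)-\sum_i\chi_0(\cC_i)=\iota+\lambda o+\sum_i\big[\lambda(v_i-2)+1-e_i\big].
\]
The bracket is $0$ if $v_i=2$. It is positive if $3\le v_i<r$, since $\lambda>r/2$, and it equals $q-e_i$ if $v_i=r$. Hence the increment is non-negative. It vanishes only in a {\it tree step} ($\iota=o=0$ and all $v_i=2$) or an {\it internal step} ($j=1$ and $e_1\ge q$). There are at most $s\chi$ other, {\it costly}, steps, and the values of $o$ sum to at most $\chi$.

No internal step can occur in a $K_r$-tree, as the blocks are distinct. So a component formed without costly steps is a $K_r$-tree. This proves the first assertion, and we may assume $\chi>0$.

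Say that a component has {\it width} at most $w$ if there are a vertex set $S$ and $K_r$-trees $T_i$, disjoint outside $S$, with $|S|+\sum_i|S\cap V(T_i)|\le w$ and the following property. The union of the component is a spanning subgraph of a graph obtained from the {\it core} $\cl{K_S\cup\bigcup_iT_i}$ by gluing further $K_r$-trees, with otherwise new vertices, along edges of the core. A $K_r$-tree has width $0$. Any vertex can be put into $S$ at a cost of at most $8$: if it lies in a glued tree, we also put in the base of that tree and make the tree one of the $T_i$.

An internal step does not increase the width, since by $3$-connectivity its block lies in the core or in a glued tree. Nor does a tree step in which at most one component is not a $K_r$-tree. In any other step, put into $S$, in each component, all vertices that it shares with $Q$ or another component. Then take the union and add $Q$ to $S$. The sum of the widths grows by at most $C(1+o)$. Each tree step of this last kind reduces the number of components that are not $K_r$-trees, so there are no more of these than costly steps. The final width is therefore at most $C\chi$.

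Apply Lemma \ref{L_spread} to each $T_i$ and $S\cap V(T_i)$, and let $U$ be the union of $S$ and the resulting sets. Let $Q\not\subseteq U$ be a near-clique of $K_U\cup\bigcup_iT_i$. If $|Q\cap U|\ge3$, then by (1) at least $r-3\ge2$ of its pairs are missing. So $Q\setminus U$ has at least three vertices, and $Q$ lies in a single $T_i$. By (2), all edges of $Q$ belong to $T_i$, so $Q$ is a block of $T_i$.

It follows that $K_U\cup\bigcup_iT_i$ contains the core. Hence each block of the diagram that is not inside $U$ is a block of some $T_i$ or of a glued tree. There are at most $(v+C\chi)/s$ of these.

Finally, at most $|U|^r$ blocks lie inside $U$. In a connected ordering of all $k$ blocks, at most $sk+2-v\le C\chi^r$ of them bring fewer than $s$ new vertices. Only these increase the cycle rank, each by at most $q$.
\end{proof}

\subsection{The counting lemma}

\begin{definition}[Marked diagrams]
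Let $m\ge1$ and $2\le\ell\le L$. An {\it $(m,\ell,L)$-diagram} is a diagram with at most $L$ blocks, a list of $m$ {\it marked} pairs, and a connected set of at most $\ell$ blocks, its {\it skeleton}, that contains the marked pairs. We require that
\begin{itemize}
\item[(a)] a pair lying in only one block is a leaf or is marked; and
\item[(b)] the blocks outside the skeleton can be listed so that each has a {\it top} pair lying in the skeleton or in a previously listed block, where the tops are distinct and no top is an unmarked leaf.
\end{itemize}
\end{definition}

\begin{lemma}[Counting lemma]\label{L_count}
Summing over the leaf sets $B$ and lists of marks that arise from $(m,\ell,L)$-diagrams of excess $\chi$, we have
\[
\sum p_*^{|B|}\le C_m\,M\,\ell^{Cm}\,(L^Cp_*)^\chi,
\]
where $C_m$ depends only on $m$ and $r$.
\end{lemma}

\begin{proof}
Take $U$ from Lemma \ref{L_str}, and add to it the vertices of the first mark. Call the $k$ blocks not inside $U$ {\it outer}. List the skeleton in a connected order starting at the first mark, followed by the other blocks as in (b). Each outer block then has an {\it attaching pair} that is inside $U$ or in an earlier outer block. Outside the skeleton, we take this pair to be the top. The other $q$ pairs of the block are its {\it slots}.

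A block whose attaching pair is not inside $U$ is attached to the first slot equal to that pair. The first block attached to a slot is the {\it child} of that slot. Outer blocks that are not children are {\it roots}. We obtain a forest of $y$, say, $q$-ary trees.

By Lemma \ref{L_str}, $i:=sk+|U|-v\le C\chi$. A block that brings $s$ new vertices has only new slots. So at most $2qi$ slots are {\it repeated}, meaning that they lie inside $U$ or equal another slot. There are $dk+y$ childless slots. Those that are not repeated lie in only one block, so by (a) they are leaves unless marked. On the other hand,
\[
|B|=1+\chi+\lambda(v-2)\le dk+1+C\chi .
\]
Hence $y\le C(\chi+m)$, and at most $C(\chi+m)$ leaves are not unmarked, unrepeated, childless slots.

We record these remaining leaves, the marks, and the attaching pairs of the roots by $j\le C(\chi+m)$ {\it pointers}. Each pointer can be taken to a pair inside $U$, a repeated slot, or a slot of a skeleton block. For marks this is clear. A remaining leaf that is unmarked and unrepeated has a child, which by (b) is in the skeleton. A root attached outside $U$ shares its attaching pair with another block, and by (b) one of the two is in the skeleton. Slots of skeleton blocks have depth at most $\ell$ in the forest.

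The forest, $|U|$ and the attaching pairs of the roots define an abstract structure on $v+i$ vertices. It has at most $L^{C\chi}n^v$ maps onto $v$ vertices of $K_n$. The map and the pointers determine $B$ and the marks. Each diagram is described $s!^k$ times, once for each way of ordering the vertices of each outer block outside its attaching pair. Since $p_*^{|B|}=p_*^{1+\chi}(\gamma n)^{2-v}$ and $s!\gamma^s=\alpha$, each forest with its pointers contributes at most $CM(L^Cp_*)^\chi\alpha^{-k}$.

Now grow a random forest from $y$ roots, giving each slot a child with probability $1/q$. A given forest with $k$ blocks appears with probability $d^y\alpha^{-k}\ge\alpha^{-k}$. So it suffices to bound the expected number of choices of the pointers. Choose the slots of depth at most $\ell$ one at a time. Each equals or descends from a slot of the at most $y+j\ell$ blocks spanned by the roots and the earlier choices. The branching is critical, so each such slot offers at most $\ell+1$ choices on average. There are at most $C(\chi+1)^2$ other targets for a pointer. The expected number of choices is thus at most
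\[
\big(C(\chi+m)\ell\big)^{C(\chi+m)}\le C_m\,\ell^{C m}L^{C\chi},
\]
since $\chi\le(q+1)L$. The sums over $y$, $j$, $i$ and $|U|$ are absorbed in this bound.
\end{proof}

In all applications $L$ is a small power of $n$, so that $L^Cp_*\le p_*^{1/2}$.

\subsection{Tree witness graphs}

We recall some facts from \cite[\S3]{BKKP}. A {\it tree witness graph} (TWG) for a pair $e$, its {\it root}, is either $e$ itself, or is obtained from a block containing $e$ by deleting $e$ and replacing each of the other $q$ pairs by a TWG for it, on otherwise new vertices. The TWGs arising in this recursion are its {\it branches}, and its {\it order} is its number of blocks. A TWG of order $k$ is the leaf set, of size $dk+1$, of a diagram of excess $0$. The number of these for a given pair is
\begin{equation}\label{E_TWG}
(n-2)_{sk}\,s!^{-k}\,\mathrm{FC}_d(k),
\end{equation}
where $\mathrm{FC}_d(k)\asymp\alpha^kk^{-3/2}$ is the number of $q$-ary trees with $k$ nodes \cite[Lemma 3.8]{BKKP}.

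Let $S$ be a proper subset of the edges of a TWG $T$ for $e$, spanning $\sigma(S)$ vertices outside $e$. By \cite[Lemma 3.16(1)]{BKKP}, $|S|\le\lambda\sigma(S)$, with equality only if $S$ is $T$ minus a branch. Consequently, if a diagram contains $e$ and $T\not\subseteq B$, then adding $T$ raises its excess by at least
\begin{equation}\label{E_add}
1+\lambda\sigma(T\cap B)-|T\cap B|\ge1 .
\end{equation}

\begin{corollary}[Unions of TWGs]\label{C_TWG}
Let $j\le3$. Consider the $j$-tuples of TWGs of order at most $L$ that together form a diagram of excess $\chi$. The sum of $p_*^{|T_1\cup\cdots\cup T_j|}$ over these is at most $ML^C(L^Cp_*)^\chi$.
\end{corollary}

\begin{proof}
Mark the roots, and let the skeleton be the whole diagram. The description in the last proof determines the outer blocks. We recover each $T_i$ from its root by deciding, at each pair reached, whether it is a leaf and, if not, which block comes next. This decision is forced unless the pair is inside $U$, repeated or pointed to. A $K_r$-tree has at most $r|U|$ pairs inside $U$. So at most $L^{C(\chi+1)}$ tuples have a given description.
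\end{proof}

\section{The barely subcritical regime}\label{S_sub}

In this section $a>0$ is small, $L=n^{2a}$, and $G=\Gnp$, where $p=xp_*$ and $1/2\le x\le1-n^{-a}$.

\subsection{Witnesses}

For each edge added by the dynamics, fix a block that adds it. As in \cite{BBM12}, the {\it witness} of $e\in G$ is the leaf $e$. The witness of an added edge consists of its block and the witnesses of the other $q$ pairs of that block. A witness is a diagram. If its excess is $0$, then its leaves form a TWG, by Lemma \ref{L_str}.

When we complete a skeleton by witnesses, we list their blocks from latest to earliest and take the top of each to be the edge it adds. This gives condition (b).

\begin{lemma}[Small witnesses]\label{L_small}
W.v.h.p., every witness has at most $L$ blocks. Moreover, for each $g\in G$, at most $L^C$ copies of $K_r$ in $\cl G$ contain an edge whose witness uses $g$.
\end{lemma}

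\begin{proof}
We argue as Aizenman and Lebowitz \cite{AL88} do. The first witness with more than $L$ blocks has at most $qL+1$. Apply Lemma \ref{L_count} with the whole witness as skeleton. Those with excess at least a large constant contribute $O(n^{-A})$. The others have $|B|\ge L$ by Lemma \ref{L_str}, and so carry a further factor $x^{|B|}\le e^{-n^a}$.

For the second claim, take $j$ such copies, mark all of their pairs, and add the witnesses of these pairs. On the first event, the expected number of $j$-tuples is at most $C_jML^{Cj}$. Now use Markov's inequality with $j$ large.
\end{proof}

\subsection{A central limit theorem}

Let $\rho=\rho(x)=\sum_k\mathrm{FC}_d(k)\alpha^{-k}x^{dk+1}$, which is the least positive root of $\rho=x+\rho^q/\alpha$. Then $\rho'=(1-q\rho^d/\alpha)^{-1}$, and $(\rho_*-\rho)/\sqrt{1-x}$ tends to a positive constant as $x\uparrow1$.

\begin{proposition}[Subcritical fluctuations]\label{P_sub}
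Let $Z=|\cl G|$. Uniformly in $x$,
\[
\E Z=(\rho+O(n^{-c}))M,\qquad \frac{\partial}{\partial x}\E Z\sim\rho'M,\qquad \Var Z\sim\rho\rho'^2M,
\]
and $(Z-\E Z)/\sqrt{\Var Z}$ is asymptotically standard normal.
\end{proposition}

\begin{proof}
We first prove this for the number $W$ of TWGs of order at most $L$ in $G$. In the sums below, truncating at order $L$ and requiring vertices to be distinct cause a relative error $O(L^2/n)$. The first two claims thus follow from \eqref{E_TWG}.

The variance is the sum of $p^{|T\cup T'|}(1-p^{|T\cap T'|})$ over TWGs $T,T'$ with a common edge. By Corollary \ref{C_TWG}, unions of positive excess contribute $o(M)$. If the excess is $0$, then the union is a $K_r$-tree, the common blocks form a subtree with $k_0\ge0$ blocks, and $|T\cap T'|=dk_0+1$. So $T$ and $T'$ share exactly one common branch, and no other vertices. The common branch has total weight $\rho M$. Each TWG is recovered from it by climbing to the root, and by \eqref{E_id} each step of the climb has weight $q\rho^d/\alpha$. Each climb therefore has total weight $\rho'$, and $\Var W\sim\rho\rho'^2M$.

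By Corollary \ref{C_TWG}, the sum in (T2) is at most $ML^C=o(M^{3/2})$. This gives normality.

To pass to $Z$, note that $|Z-W|$ is at most the number of witnesses of positive excess plus the number of pairs of distinct TWGs with a common root. So $\E|Z-W|\le ML^Cp_*^{1/s}$, by Lemmas \ref{L_count} and \ref{L_small}, Corollary \ref{C_TWG} and \eqref{E_add}.

Write $\Delta_gZ=Z(G+g)-Z(G-g)$, and likewise for $W$. On the event in Lemma \ref{L_small} for both graphs, $\Delta_gZ=\Delta_gW$ unless one of the following holds in $G+g$:
\begin{itemize}
\item a witness of positive excess uses $g$;
\item two TWGs containing $g$ have the same root; or
\item the root of a TWG containing $g$ has a witness in $G-g$.
\end{itemize}
Each case gives a diagram of positive excess in which $g$ is a marked leaf. So $\P(\Delta_gZ\ne\Delta_gW)\le L^Cp_*^{1/s}$. Both differences have third moments at most $L^C$, by Lemma \ref{L_small} and Corollary \ref{C_TWG}. By H\"older's inequality, $\E(\Delta_gZ-\Delta_gW)^2\le n^{-c}$. Russo's formula now transfers the derivative, and the Efron--Stein inequality gives $\Var(Z-W)=o(M)$.
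\end{proof}

\subsection{Long chains contain free relays}

Recursively, call a pair $g$ {\it supported} if either $g\in G$, or the other $q$ pairs of some block containing $g$ are supported by disjoint sets of edges. By the BK inequality, \eqref{E_id} and induction on the depth of the recursion, this has probability at most $\rho_*p_*$. The second alternative has probability at most $(\rho_*-1)p_*$.

Call $g$ {\it threatened} if $d$ other pairs of some block containing $g$ are disjointly supported. By the Harris inequality and \eqref{E_id},
\begin{equation}\label{E_harris}
\P(\text{none of $j$ given pairs is threatened})\ge\big(1-(\rho_*p_*)^d\big)^{jqn^s/s!}\ge3^{-j}.
\end{equation}

\begin{definition}[Relays and chains]
A {\it relay} consists of two blocks $Q,Q'$ meeting in a pair $h$, its {\it hinge}, together with pairs $e\subseteq Q\setminus h$ and $f\subseteq Q'\setminus h$, its {\it input} and {\it output}. Its other $2d$ pairs are its {\it sides}. A {\it third} near-clique is one other than $Q$ and $Q'$.

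A {\it chain} over $Y=\cl G$ is a tree of blocks $R_1,\ldots,R_k$, with distinct pairs $g_0,\ldots,g_k\notin Y$, such that $R_i$ consists of $g_{i-1}$, $g_i$ and $d$ edges of $Y$. If $g_i$ is disjoint from $g_{i-1}$ and $g_{i+1}$, then $R_i,R_{i+1}$ form a relay. This relay is {\it free} if no third near-clique of $Y+g_i$ contains its hinge or a side.
\end{definition}

\begin{lemma}[Free relays]\label{L_chain}
W.v.h.p., every chain of length $\lceil\log^2n\rceil$ contains a free relay.
\end{lemma}

\begin{proof}
Take a chain with no free relay, and split it into consecutive couples of blocks. For each couple that is a relay with all sides in $G$, fix a near-clique showing that it is not free, and call this its obstacle.

Consider the chain together with boundedly many obstacles and the witnesses of all their edges in $Y$. Declare $g_0$ a leaf, which costs a factor $1/p_*$. Mark $g_0$, $g_k$ and the pairs of the obstacles, and let the chain and obstacles be the skeleton. By Lemmas \ref{L_str} and \ref{L_count}, w.v.h.p.\ every such family has cycle rank at most a constant $K$. Each mark costs only a polylogarithmic factor, so $K$ does not depend on the number of obstacles.

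Let $\cC$ consist of the nodes $R_i$ and $g_i$. Call a couple {\it plain} if, in every such family with at most two obstacles, all edges leaving $\cC$ from its blocks and its middle pair are pendant. At most $2K$ couples are not plain, since otherwise a family with at most $4K+2$ obstacles would violate \eqref{E_pend}. So there are $c\log^2n$ consecutive plain couples.

In a plain couple the $2d$ sides are disjointly supported. If it is a relay, then in addition either some side is supported by the second alternative, or all sides are in $G$ and, disjointly, a side or the hinge is threatened. By the BK inequality and \eqref{E_harris}, this has probability at most $(\rho_*p_*)^{2d}$ in general, and at most $(\rho_*^{2d}-3^{-2d-1})p_*^{2d}$ for a relay.

At most $(qn^s/s!)^2$ couples start at a given pair, and at least $cn^{2s}$ of them are relays. By \eqref{E_id}, their probabilities sum to at most $1-c$. The events for different plain couples occur disjointly. So a run of $c\log^2n$ plain couples has probability at most $n^2(1-c)^{c\log^2n}$.
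\end{proof}

\section{The relocation process}\label{S_proc}

Let $b>0$ be small, and put
\[
\theta=n^{-b},\qquad p_0=(1-\theta^4)p_*,\qquad L=\theta^{-8},\qquad t_*=\lceil\theta M\rceil .
\]
We start from the {\it initial graph} $G_0=\cG_{n,p_0}$, to which Section \ref{S_sub} applies with $a=4b$. Further edges come from a sequence of independent uniform pairs, the {\it arrivals}. In this section, quantities written $O(1)$ may depend on $b$.

\subsection{Tokens}

We grow a colored graph $X$, starting from $X_0=\cl{G_0}$ with all edges black.

\begin{definition}[Tokens]
A relay is a {\it token} if its sides are black, its hinge is red, its input is in $X$, its output is not, and none of its pairs other than the input lies in a third near-clique of $X$.
\end{definition}

Step $t=1,\ldots,t_*$ has three parts, and $X_t$ is the graph at its end.

\begin{enumerate}
\item If there is no token, the step is {\it external}, and $f_t$ is the next arrival. Otherwise we select a token, relocate it, and let $f_t$ be its new output. Its hinge and sides turn gray, and it is now {\it spent}.
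\item If $f_t\notin X$, we add it in gray, and call it a {\it seed}.
\item We run rounds of the following {\it cascade} until nothing changes. In each round we add, in red, the missing pairs of all open near-cliques that are not second blocks of current tokens.
\end{enumerate}

The near-cliques created in parts (2) and (3) are the {\it new} near-cliques of the step. A token that stops being one without being spent is {\it released}. At the start of an external step, $X$ is the closure of the initial graph and the arrivals so far.

\smallskip
{\bf Selection.} At step $t$, a token born in step $u<t$ has as its {\it level} the position of the highest binary digit in which $u$ and $t$ differ. We select uniformly among the tokens of lowest level. This rule matters only in Section \ref{S_win}.

\smallskip
{\bf Relocation.} Let $X^-$ be $X$ without the hinge and sides of the selected token. A relay with the same input is {\it admissible} if its other pairs are not in $X^-$, and lie in no third near-clique once its hinge and sides are added to $X^-$. We move the token to a uniformly random admissible relay, by a uniformly random isomorphism fixing the input. We apply the same move to the {\it record}, which consists of the initial graph, the arrivals and the selections so far.

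\smallskip
The {\it plain process} is the same process without relocations. It is simply an exploration of the closures in the random graph process.

\begin{lemma}[Invariance]\label{L_inv}
At each step the record has the same law as in the plain process. The current state, the past sizes of $X$, and the set of external steps are those that the plain process produces from this record. The same holds if we relocate only in an independent random set of steps.
\end{lemma}

\begin{proof}
A relocation is a bijection between the edges of $X$ before and after. It maps the two blocks of the token to their new positions. All other near-cliques, before and after, avoid the moved pairs. Hence it preserves the near-cliques of every subgraph of $X$. So it commutes with all earlier rounds, and it preserves tokens and their birth steps.

The records obtainable from one another by this move therefore have equal probabilities. They also have the same $X^-$, and so the same admissible relays. Choosing uniformly among them preserves the law.
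\end{proof}

Black edges never move, so they have witnesses in the original graph $G_0$. A black edge outside $G_0$ lies in a black $K_r$, so the sides of a token lie in $G_0$. The expected number of sets of $j$ relays with a given input and disjoint sides in $G_0$ is at most $C^j/j!$. So w.v.h.p.\ $G_0$ ensures that
\begin{equation}\label{E_inputs}
\text{each pair is the input of at most $\log n$ selected tokens.}
\end{equation}
From now on we assume this property of $G_0$ and the conclusion of Lemma \ref{L_small}. We also stop the process if a selected token has fewer than $n^{2s}/\log n$ admissible relays. Lemma \ref{L_unif} will show that w.v.h.p.\ this never happens.

\subsection{Clusters and histories}

In the following definitions we view the state as produced by the plain process from the current record. Let $Y$ be the closure of the current initial graph. It has the law of $X_0$, and consists of the black edges and the sides of spent tokens.

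A near-clique of $X$ is {\it late} if it is not one of $Y$. Order the late near-cliques by appearance, breaking ties arbitrarily. Give each a {\it trigger}, one of the edges whose addition created it. A trigger that is not a seed was the missing pair of the first near-clique containing it, which we call the {\it parent}. Passing repeatedly to parents gives a {\it trigger path}, whose last member is triggered by a seed.

A {\it collision} is a late near-clique together with one of its pairs, other than its trigger, that lies in an earlier late near-clique or was already a seed. So if a late near-clique has no collision, then its edges at the time it appeared, other than its trigger, are all in $Y$. A spent token is {\it clean} if no third near-clique contains its hinge or a side. Otherwise there is a collision at one of these pairs.

\begin{definition}[Clusters]
The {\it clusters} are the components of the family of late near-cliques, after discarding the blocks of clean spent tokens. The {\it load} of a cluster is its total number of collisions, seeds and spent tokens. Its {\it frame} is the union of the trigger paths starting at
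\begin{itemize}
\item each member with a collision;
\item the first member containing each seed or pair of a collision; and
\item the second block of each of its spent tokens.
\end{itemize}
\end{definition}

A member outside the frame shares its pairs, other than its trigger, only with its children, and these are also outside the frame. This gives the first of the next two facts. The second follows by induction on the rounds of the cascade.

\begin{itemize}
\item[(F1)] The incidence graph of a cluster is that of its frame with trees attached. So the frame is connected, and every path from the frame to a member $R$ lies in the frame and the trigger path of $R$.
\item[(F2)] The new near-cliques and released tokens of step $t$ are joined to $f_t$ by paths that use only such blocks. In particular, they lie in one cluster.
\end{itemize}

\begin{definition}[Histories]
A {\it history} is a connected union of $O(1)$ trigger paths of length $O(\log^3n)$ that contains $O(1)$ seeds and spent tokens. We require that each edge that a member had when it appeared is black, a seed, a side of a spent token whose blocks are both in the history, or a pair of an earlier member. A single seed also counts as a history.
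\end{definition}

Suppose that all loads are $O(1)$ and all trigger paths have length $O(\log^3n)$. Then a frame, with any $O(1)$ further trigger paths from its cluster, is a history. So every edge that is not black has a history. For a red edge, take the trigger path of the first near-clique containing it, with the frame of its cluster. For the hinge or a side of a spent token, take the token with the history of its input.

\subsection{Trials}

To estimate conditional probabilities, we allow $O(1)$ conditionally independent experiments after the selection in each step. They do not affect the real run.
\begin{itemize}
\item A {\it full trial} completes the step on a copy of the state.
\item A {\it blank trial} draws a uniformly random relay from the selected input. In one step, we may use a prescribed pair $e_0$ as the input instead.
\end{itemize}
An {\it obstacle} of a blank relay is a third near-clique, in the union of $X$ and all pairs of the relay, that contains a pair of the relay other than the input.

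A {\it configuration} is a connected union of $O(1)$ histories (from the real run or from full trials), blank relays and obstacles, completed by the witnesses of its black edges. It must contain a history of each non-black edge of $X$ in an obstacle, and of each input of a blank relay other than $e_0$. A seed in it is {\it free} unless the spent token that produced it is also in it. Its {\it draws} are the random choices that produced its free seeds, spent tokens and blank relays.

\begin{lemma}[Counting configurations]\label{L_conf}
Fix $j,\kappa\ge0$, and let $I$ be a set of steps. The expected number of configurations with cycle rank at least $\kappa$, and at least $j$ free seeds drawn during $I$, is at most
\[
n^{3-c\kappa^{1/r}}(|I|/M)^j .
\]
Here a configuration may carry $O(1)$ distinguished pairs, and those with the same draws and distinguished pairs are counted once.
\end{lemma}

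\begin{proof}
Order the blocks as follows: witnesses, real near-cliques by appearance, those of full trials, blank relays, obstacles. The leaves are those of the witnesses, the free seeds, the sides of spent tokens and blank relays, and $e_0$ if it is used. This is a diagram.

Let the skeleton consist of the histories, blank relays and obstacles. Mark the distinguished pairs and the seeds. Mark also all pairs of spent tokens, of blank relays, of obstacles, and of the starting member of each trigger path. We obtain an $(O(1),O(\log^3n),L^2)$-diagram.

Given $B$ and the marks, there are $O(1)$ ways to specify which marks are leaves of witnesses, which are free seeds, and which form the drawn relays. Condition on $G_0$ and reveal the draws in order. By \eqref{E_inputs}, the conditional probabilities of drawing a given relay sum over all steps to $O(n^{-2s}\log^2n)=p_*^{2d}n^{o(1)}$. Those of drawing a given seed during $I$ sum to $O(|I|n^{-2}\log n)=p_*n^{o(1)}|I|/M$.

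So each $B$ and list of marks contributes at most $n^{o(1)}p_*^{|B|-1}(|I|/M)^j$, where the $-1$ is for $e_0$. By Lemma \ref{L_str}, $\chi\ge c\kappa^{1/r}$. Now apply Lemma \ref{L_count}.
\end{proof}

\begin{lemma}[Cluster lemma]\label{L_clus}
There is a constant $K=K(r,A,b)$ such that w.v.h.p., at all times, each cluster has load at most $K$ and $n^{o(1)}$ members, and each trigger path has length at most $\log^3n$. In particular, by {\rm (F2)}, each step adds $n^{o(1)}$ edges and near-cliques.
\end{lemma}

\begin{proof}
Reveal seeds and near-cliques one at a time, until a load first exceeds $K$ or a length first exceeds $\log^3n$. Each addition merges at most $C$ clusters and contributes at most $C$ to the load. Spending a token increases no load. So at this moment all loads are at most $CK$.

{\bf A long path.} Call a pair of its cluster {\it spoiled} if it is a seed, the pair of a collision, or the trigger of a member with a collision. Only $O(1)$ members of the path contain spoiled pairs. So the path has $\lceil\log^2n\rceil$ consecutive members without spoiled pairs, away from its three latest members. They form a chain over $Y$. By Lemmas \ref{L_chain} and \ref{L_inv}, w.v.h.p.\ the chain contains a free relay.

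Suppose that, before the output of this relay was added, a third near-clique $R$ contained one of its pairs other than the input. By freeness, $R$ is late. The pair is not spoiled, so it is the trigger of $R$, and hence it is the hinge. Since the hinge is not spoiled, $R$ has no collision. Then $R$ is a near-clique of $Y$ plus the hinge, contradicting freeness.

Therefore the relay was a token from the addition of its hinge until the addition of its output. So the output is a seed, and hence spoiled. This is a contradiction.

{\bf A large load.} The frame of the cluster is a history. Suppose that it has $k$ members, $x$ collisions, $j$ free seeds and cycle rank $\kappa$. Exactly $k-1+\kappa$ of its incidences are not the first incidence of their pair. These include all but $j$ of the $k+x$ triggers and collisions, so $x\le\kappa+j$. The cluster has at most $x$ spent tokens, and at most $j+x$ seeds. Hence $K<3\kappa+4j$. By Lemma \ref{L_conf}, this has probability $O(n^{-A})$ if $K$ is large.

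{\bf Size.} Any $j$ members of a cluster now lie in a common history. By Lemma \ref{L_conf}, the expected number of such $j$-tuples is at most $n^3$, for each fixed $j$. Markov's inequality completes the proof.
\end{proof}

A full trial has the law of a real step. So w.v.h.p.\ each full trial violates Lemma \ref{L_clus} with conditional probability $O(n^{-A})$, and we ignore such outcomes below.

\subsection{The law of a step}

An {\it arm} of a blank relay consists of the relay, one obstacle, and the histories and witnesses of the edges of $X$ in that obstacle. It has at most $L^2$ pairs.

\begin{lemma}[Rare events]\label{L_rare}
W.v.h.p., at each step and for all pairs $e\ne g$, each of the following has conditional probability at most $n^{-c}$:
\begin{enumerate}
\item a blank relay from $e$ has a pair other than $e$ in $X$;
\item it has an arm that is not a tree, or in which $e$ lies in two blocks;
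\item it, or one of its arms, contains $g$.
\end{enumerate}
If $e$ is the selected input, the same holds for these events in a full trial:
\begin{enumerate}\setcounter{enumi}{3}
\item a new near-clique contains a pair of the relocated relay other than its output;
\item a new near-clique, or the relocated relay, contains $g$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $j$ be a large constant, depending only on $r$ and $A$. Suppose that one of the events has conditional probability above $n^{-1/j}$, and make $j$ trials. With conditional probability at least $1/(2n)$, the event occurs in all of them and their first blocks are distinct. It suffices to show that this outcome has probability $O(n^{-A-7})$.

In cases (2) and (3), take the union of the offending relays and arms. In cases (4) and (5), take the relays with the history of $e$, and for each offending near-clique its trigger path and the frame of its cluster. By (F1) and (F2), the latter contain a path from the output to that near-clique which avoids the blocks of the relay.

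In cases (2) and (4), none of the $j$ edges from $e$ to a first block is pendant. In cases (3) and (5) at most one is, as its far side would contain $g$. By \eqref{E_pend}, the cycle rank is at least $(j-1)/2$, and Lemma \ref{L_conf} applies.

For (1), first consider a side lying in $X$, and include its history or witness. Such a side need not be declared a leaf on account of the relay. So the proof of Lemma \ref{L_conf} gains a factor $p_*$ for each of the $j$ relays, which suffices. It follows that $X$ has maximum degree $O(n^{1-c})$, and this handles the hinge and the output.
\end{proof}

\begin{lemma}[Almost uniform seeds]\label{L_unif}
W.v.h.p., every selected token has at least $cn^{2s}$ admissible relays. Moreover, the law $\nu_t$ of $f_t$, given the past and the selection, satisfies
\[
\nu_t(f)=(1+O(\theta^{1/2}))/N
\]
for all but $n^{-c}N$ pairs $f$.
\end{lemma}

\begin{proof}
Call a pair $g$ {\it safe} for a graph $F$ if $g\notin F$ and no near-clique of $F+g$ contains $g$. Let $\Sigma$ be the graph of pairs that are safe for $Y$.

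{\bf Part 1.} We show that w.v.h.p.\ all codegrees in $\Sigma$ are $(\beta+O(n^{-c}))n$, where $\beta=\beta(n)\ge1/10$ is deterministic. By Lemma \ref{L_inv}, we may take $X=Y=X_0$.

Fix $e=uv$, and call a vertex $w$ {\it bad} if $uw$ or $vw$ is unsafe. Regard a random $w$ as a vertex in the first block of a blank relay from $e$. If $w$ is bad then, barring Lemma \ref{L_rare}(1), the leaves of the witnesses in some arm certify this. Barring (2) as well, $uw$ or $vw$ is threatened. By \eqref{E_harris}, $w$ is bad with probability at most $8/9+o(1)$.

Take $k=\lceil n^{c_0/4}\rceil$ random vertices, where $c_0$ is the constant in Lemma \ref{L_rare}. Let $\Xi$ be the largest number of them that are bad with disjoint certificates of at most $L^2$ edges each. The law of $\Xi$ does not depend on $e$ or on the chosen vertices. By (T1), w.v.h.p.\ $G_0$ is such that $\Xi$ is within $k^{2/3}$ of its median for most choices of the vertices.

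By Lemma \ref{L_rare}(1) and (3), for most choices $\Xi$ equals the number of bad vertices chosen, since $k^2L^2n^{-c_0}\to0$. For most choices, this number is within $k^{2/3}$ of $k$ times the proportion of bad vertices. The claim follows.

{\bf Part 2.} We show that w.v.h.p.\ each vertex $u$ is in at most $\theta^{1/2}n$ pairs of $\Sigma$ that are unsafe for $X$. Suppose not, and fix $e\ni u$. With conditional probability at least $\theta^{1/2}/2$, a blank relay from $e$ then has an obstacle containing an edge of $X\setminus Y$. The corresponding arm contains a history, and so a free seed.

By Lemma \ref{L_rare}(2) and (3), with conditional probability at least $(\theta^{1/2}/4)^j$, each of $j$ trials has such an arm, and these arms meet only at $e$, which lies only in their first blocks. Their union has $j$ free seeds. By Lemma \ref{L_conf}, this has probability at most $n^3(2\theta)^j$. Taking $j$ large proves the claim.

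{\bf Part 3.} Let $e$ be the selected input. Let $w_0(f)$ count the relays from $e$ to $f$ whose hinge and sides lie in $\Sigma$. By Part 1, the adjacency matrix of $\Sigma$ differs from the constant matrix with entries $\sqrt\beta$ by $O(n^{1-c})$ in operator norm.

Both $\sum_fw_0(f)$ and $\sum_fw_0(f)^2$ count copies of fixed graphs in $\Sigma$, with some vertices confined to the common neighborhood of $e$. Replacing the edges by the constant $\sqrt\beta$, one at a time, gives
\[
\sum_fw_0(f)\asymp n^{2s},\qquad N\sum_fw_0(f)^2=(1+O(n^{-c}))\Big(\sum_fw_0(f)\Big)^2 .
\]
So $w_0(f)$ is within a factor $1\pm n^{-c}$ of its average, for all but $n^{-c}N$ pairs $f$. The hinge and each side have an endpoint outside $e\cup f$. By Part 2, requiring them to be safe for $X$ removes $O(\theta^{1/2}n^{2s-2})$ relays for each $f$.

Note that $|X|=O(M)$, by Proposition \ref{P_sub}, Lemma \ref{L_clus} and the concentration of $|X_0|$. (The latter holds w.v.h.p., by (T1) applied to the largest number of edges of $X_0$ that can be given witnesses of at most $L$ blocks using no edge more than $L^C$ times. By Lemma \ref{L_small}, this number is $|X_0|$.) Hence, by Lemma \ref{L_rare}, all but $O(n^{2s-c})$ relays from $e$ have the following properties:
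\begin{itemize}
\item no pair other than $e$ is in $X$;
\item each obstacle contains exactly one pair of the relay;
\item no obstacle contains the hinge or a side of the selected token; and
\item the output is not the output of a token.
\end{itemize}
Such a relay is admissible if and only if its hinge and sides are safe for $X$. The lemma follows by applying Markov's inequality to the outputs of the remaining relays.
\end{proof}

\subsection{The hazard of a pair}

Given the past and the selection in step $t$, let $H_t(g)$ be the sum of the following two probabilities.
\begin{itemize}
\item The probability that $f_t=g$, or that a new near-clique contains $g$.
\item If a token with input other than $g$ is selected, the probability that a blank relay, or one of its obstacles, contains $g$.
\end{itemize}

\begin{lemma}[Hazard lemma]\label{L_haz}
W.v.h.p., for every pair $g$ and every interval $I$ of steps that begins with an external step,
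\[
\sum_{t\in I}H_t(g)\le n^{o(1)}|I|/M+n^{-c}.
\]
\end{lemma}

\begin{proof}
Fix $g$, $I$ and a large constant $j$. We bound $j$th moments, on the event that the previous lemmas hold and $I$ begins with an external step.

Consider the external steps first. The events $f_t=g$ contribute at most $t_*/N\le p_*$. If $j$ full trials each create a near-clique containing $g$, then by (F2) they give a configuration with $j$ free seeds drawn during $I$. By Lemma \ref{L_conf}, the $j$th moment of this part of the sum is $O(n^3(|I|/M)^j)$.

Let $\Lambda$ be the sum over the other steps. For such a step $t$, let $\pi(t)$ be the step whose seed ends the trigger path of the selected token. Then $\pi(t)\in I$, because no near-clique is open at the start of $I$. By Lemma \ref{L_clus} and \eqref{E_inputs}, each step has $n^{o(1)}$ preimages under $\pi$.

Successful trials at $j$ such steps, together with their relays and the histories of their inputs, give a configuration connected through $g$. It contains at most $K_j=O(1)$ spent tokens. So, for each of these steps $t$, one of $\pi(t),\ldots,\pi^{K_j+1}(t)$ contributes a free seed. Call two steps {\it related} if these lists intersect. Pairwise unrelated steps give $j$ distinct free seeds drawn during $I$.

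Each step is related to $n^{o(1)}$ others, and $H_t(g)\le3n^{-c_0}$ by Lemma \ref{L_rare}. So, if $\Lambda>n^{-c_0/2}$, the sum of $\prod_iH_{t_i}(g)$ over unrelated $j$-tuples is at least $\Lambda^j/2$. By Lemma \ref{L_conf}, the expectation of this sum is $O(n^3(|I|/M)^j)$. Markov's inequality and a union bound over $g$ and $I$ complete the proof.
\end{proof}

\section{The jump}\label{S_jump}

\begin{proposition}[Percolation within $t_*$ steps]\label{P_jump}
With probability $1-O(\theta^{1/3})$, the initial graph percolates once the arrivals used in the first $t_*$ steps of the plain process are added. Consequently, with probability $1-O(\theta^{1/3})$,
\[
(\rho_*-C\theta^2)M\le|\cl{G(n,\tau-1)}|\le(\rho_*+\theta^{2/3})M .
\]
\end{proposition}

\begin{proof}
The second claim follows from the first. Indeed, by Proposition \ref{P_sub} and Chebyshev's inequality, $|X_0|=(\rho_*-\Theta(\theta^2))M$ with probability $1-O(1/n)$. The last closure before percolation is then $X_{t-1}$ for some external step $t\le t_*$. By Lemma \ref{L_clus}, it has at most $|X_0|+t_*n^{o(1)}$ edges.

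{\bf Part 1: independent seeds.} By Lemma \ref{L_inv}, we may relocate only in {\it active} steps, each step being active independently with probability $\theta^2$. The conclusion of Lemma \ref{L_unif} is a property of the record, so it still holds w.v.h.p.

Take an independent list of uniform pairs. In an active step, with probability $1/2$, we {\it offer} the next entry $f$ of the list. If $f\notin X$ and $\nu_t(f)\ge1/(2N)$, we set $f_t=f$, and otherwise $f$ is {\it rejected}. In all remaining cases of an active step, we sample $f_t$ from the residual law, so that overall it has law $\nu_t$.

Let $S$ consist of an independent Poisson number of initial entries of the list, with mean $\theta^2t_*/4$. W.v.h.p., all of them are offered. The set $F$ of rejected entries has $\E|F|\le n^{-c}M$. With $G_0$ the original initial graph, $G^+=G_0\cup S$ is a binomial random graph of density $(1+\sigma)p_*$, where $\sigma\sim\theta^3/4$.

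{\bf Part 2: TWGs in $G^+$.} Following \cite{BKKP,LP23}, we use {\it balanced} TWGs, in which the $q$ branches at the root have equal order. Take order $k\sim\sigma^{-1}\log^2n$, with $q$ dividing $k-1$. By \eqref{E_TWG}, the number $N_e$ of these in $G^+$ with root $e$ has mean
\[
\mu=k^{-\Theta(1)}p_*(1+\sigma)^{dk}=e^{\Theta(\log^2n)} .
\]

Consider two of them, $T$ and $T'$, with root $e$ and a common edge. By \eqref{E_add}, either their union has excess at least $1+1/s$, or $T\cap T'$ contains $d$ of the branches at the root of $T$. In the second case, $|T\cup T'|\le3dk/2$. By Corollary \ref{C_TWG},
\[
\Var N_e\le k^Cp_*^{2+1/s}(1+\sigma)^{2dk}+k^C(1+\sigma)^{3dk/2}\le n^{-c}\mu^2 .
\]
So $N_e\ge\mu/2$ with probability $1-O(n^{-c})$. Let $T_e$ be a uniformly random one of these $N_e$ TWGs.

Let $\deg(g)$ count the balanced TWGs in $G^+$ that contain $g$. By Corollary \ref{C_TWG}, $\E\sum_g\deg(g)^2\le k^C(N\mu)^2/M$. By the Cauchy--Schwarz inequality, the expected number that meet $F$ is at most $n^{-c}N\mu$. Hence, for a uniformly random pair $e$, with probability $1-O(n^{-c})$ the graph $T_e$ exists and avoids $F$.

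The expected number of balanced TWGs in $G^+$ with height above $\sqrt k\log^2n$ is at most $CN\mu e^{-c\log^4n}$, by (T3). Each edge of a TWG in $G^+$ lies outside $G_0$ with conditional probability $O(\sigma)$, independently. So the expected number with more than $\log^3n$ edges outside $G_0$ is at most $N\mu e^{-\log^3n}$. W.v.h.p., there are none of either kind.

{\bf Part 3: survival.} Consider the blocks of $T_e$ on the paths from its root to its edges outside $G_0$. All branches hanging off these paths lie in $G_0$, so their roots are in $X_0$. Thus $e$ is in the closure of $T_e\setminus G_0$ and a set of at most $C\sqrt k\log^5n$ edges of $X_0$. This set is chosen independently of which steps are active.

An edge of $X_0$ is a side of a selected token at most once, and it moves only if that step is active. So some edge of our set moves with probability at most
\[
C\theta^2\sqrt k\log^5n=\theta^{1/2}n^{o(1)} .
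\]
Seeds never move. Let $G$ be the final initial graph together with the arrivals, so that $X_{t_*}\subseteq\cl G$. We have shown that the expected proportion of pairs missing from $\cl G$ is at most $\theta^{1/2}n^{o(1)}$. With probability $1-O(\theta^{1/3})$, this proportion is at most $\theta^{1/8}$.

In that case, all but $o(n)$ vertices have degree $(1-o(1))n$ in $\cl G$. Any two of them have a $K_{r-2}$ in their common neighborhood, so they form a clique. Extend it to a maximal clique $U$. A vertex outside $U$ has at most $r-3$ neighbors in $U$. But, by Lemma \ref{L_inv} and the Chernoff bound, w.v.h.p.\ every set of $i\le n/2$ vertices sends at least $inp_0/4$ edges of $G$ to its complement. So $U$ contains all vertices.
\end{proof}

\section{The critical window}\label{S_win}

We now relocate in every step. We realize the process as a function of independent {\it coordinates}: the edge indicators of $G_0$, and one variable for each step. The variable for a step has three parts.
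\begin{itemize}
\item A random ordering of all relays labelled by birth steps. We select the first token of lowest level.
\item Independent standard exponential variables $\xi_f$. We let $f_t$ minimize $\xi_f/\nu_t(f)$.
\item A second random ordering of all relays. We relocate to the first admissible relay with output $f_t$.
\end{itemize}
The second rule is a standard coupling (see, e.g., \cite{AS19}). It gives different outcomes for two laws with probability at most twice their total variation distance. Consequently, two sets $\Omega,\Omega'$ of admissible relays give different relays with probability at most $C|\Omega\triangle\Omega'|/|\Omega|$.

\subsection{Resampling one coordinate}

Consider two runs $X,X'$ that differ by resampling one coordinate. We identify a token with its relay and its birth step, and call it {\it flagged} if it is a token in just one run. We maintain a growing set $\cD$ of pairs with two properties.
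\begin{itemize}
\item Each pair outside $\cD$ has the same color, or is absent, in both runs, and lies in the same near-cliques.
\item All pairs of flagged tokens lie in $\cD$.
\end{itemize}
By Lemma \ref{L_small}, w.v.h.p.\ we can start with $|\cD|\le L^C$.

A step is a {\it swap} if the runs select different tokens, or if exactly one of them is external. In a swap, we at once add the pairs of the selected tokens to $\cD$. A step is an {\it accident} if it is the resampled step, or if one of the following occurs:
\begin{itemize}
\item $f_t\ne f'_t$, or the same token is moved to different relays;
\item $f_t\in\cD$, or a new near-clique in either run contains a pair of $\cD$;
\item the step is a swap, and the event in Lemma \ref{L_rare}(4) occurs in either run.
\end{itemize}

If there is no accident, the two cascades agree, by induction on the rounds. Indeed, a new near-clique of one run avoids $\cD$ and, in a swap, the hinge and sides of that run's relay. So it is a near-clique of the other run too. It cannot use the hinge or a side of the other relay, since by admissibility it would then be new there, and this would be an accident. So it is new in both runs in the same round. Only unflagged tokens are released, and the same tokens are born.

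Hence, in a step that is neither a swap nor an accident, $\cD$ need not grow. After a swap without accident, it suffices to add the pairs of the relocated relays. After an accident, we add all pairs of the seeds, relays, new near-cliques and released tokens involved. By Lemma \ref{L_clus}, an accident adds $n^{o(1)}$ pairs to $\cD$ and flags $n^{o(1)}$ tokens.

Suppose that both runs select the same token. A relay that is admissible in only one run either contains a pair of $\cD$ other than its input, or has an obstacle that does. So, by Lemmas \ref{L_rare} and \ref{L_unif}, a step other than the resampled one is an accident with conditional probability at most
\begin{equation}\label{E_acc}
C\sum_{g\in\cD}\big(H_t(g)+H'_t(g)\big)+C\theta^{1/2}\mathbf 1_{\{\text{swap}\}} .
\end{equation}

\begin{lemma}[Coupling lemma]\label{L_coup}
There is a $D=L^C$ such that w.v.h.p.\ $|\cD|\le D$ throughout, and at most $D$ steps are swaps or accidents.
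\end{lemma}

\begin{proof}
Apart from the resampled step, a swap occurs exactly when the first token of lowest level in the union of the two pools is flagged. That token is spent. If the other run spends an unflagged token, then this token becomes flagged, and we say that the flag has passed to it. Thus flags are created only by accidents, and the level of a flag never decreases.

While a flag stays at level $j$, the $j$th binary digit of $t$ is $1$ and the higher digits are constant. So the tokens of level $j$ are those born in a fixed past interval. Their number $u$ in the union does not increase, and it decreases whenever $j$ is the lowest level. At such a step, the flag causes a swap with probability $1/u$. Summing over $u$ and $j$, the conditional probabilities that a given flag causes a swap add up to $O(\log^2n)$.

Let $D_0=L^C$ bound the initial size of $\cD$. Stop when there have been $D_0$ accidents or $D_0\theta^{-1/4}$ swaps. Until then, $|\cD|\le CD_0\theta^{-1/4}$ and at most $D_0n^{o(1)}$ flags are created. So the conditional probabilities of swaps sum to at most $D_0n^{o(1)}$. By \eqref{E_acc} and Lemma \ref{L_haz}, those of accidents sum to at most
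\[
1+CD_0\theta^{-1/4}\big(\theta n^{o(1)}+\theta^{1/2}\big)=o(D_0).
\]
For adapted events, the probability that $y$ of them occur while their conditional probabilities sum to at most $y/10$ is at most $e^{-y/2}$. So w.v.h.p.\ we never stop.
\end{proof}

\subsection{The final stretch}

Let $\zeta=n^{-b'}$, where $b'>0$ is small. In particular, we require that Proposition \ref{P_sub} applies with $a=3b'$, that Proposition \ref{P_jump} applies with $\zeta^2$ in place of $\theta$, and that $\zeta^3$ exceeds all of the error terms $n^{-c}$ above. Then choose $b$ so small that $D\le\zeta^{-1/4}$.

Put $y_z=(\rho_*+z\zeta)M$. Let $J(y)$ be the number of external steps $t\le t_*$ with $y\le|X_{t-1}|\le y_1$.

\begin{proposition}[Concentration of the final stretch]\label{P_var}
There is a $y=y(n)\in[y_{-2},y_{-1}]$ for which $\Var J(y)=o(M)$.
\end{proposition}

\begin{proof}
With probability $1-O(\zeta^{2/3})$, the first run has these two properties.
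\begin{itemize}
\item[(E1)] No external step starts with $|X|\ge y_{1/2}$.
\item[(E2)] More than $D$ external steps start with $|X|\in[y_{-4},y_{-3}]$, and $O(\zeta^2M)$ start with $|X|\in[y_{-4},y_{-1/2}]$.
\end{itemize}
Indeed, by Lemma \ref{L_inv} we may check them for the plain process. There, (E1) follows from Proposition \ref{P_jump} with $\zeta^2$ in place of $\theta$, since $|X_{t_*}|=O(M)$. Each step adds an edge with conditional probability $1-O(p_*)$. So w.v.h.p.
\begin{equation}\label{E_grow}
\text{any $u\ge\log^2n$ consecutive steps add at least $u/2$ edges.}
\end{equation}
In particular, $|X|$ passes from below $y_{-4}$ to above $y_2$, with probability $1-O(1/n)$. Now (E2) follows from Proposition \ref{P_sub} and Chebyshev's inequality, as both counts are of order $\zeta^2M$.

Choose $y$ uniformly from $[y_{-2},y_{-1}]$, and resample one coordinate. By Lemma \ref{L_coup}, w.v.h.p.\ the sizes of $X_t$ and $X'_t$ always differ by at most $D$. With \eqref{E_grow}, this gives $|J(y)-J'(y)|\le CD$. If $J(y)\ne J'(y)$ and (E1) and (E2) hold, then one of the following cases occurs.

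{\bf Case 1.} An external step of the first run starts with $|X|$ within $D$ of $y$. By (E2), this has probability $O(D\zeta)$ over the choice of $y$.

{\bf Case 2.} A swap or accident occurs in a step that starts with $|X|\in(y_{-3},y_2]$. Let $t_0$ be the first step that starts with $|X|\ge y_{-4}$ and is external in both runs. By (E2), it starts with $|X|\le y_{-3}$. No flags exist at that time. So, by \eqref{E_grow}, an accident occurs within $15\zeta M$ steps of $t_0$, with no swap before it in this interval.

By \eqref{E_grow}, the first run leaves $O(\zeta M)$ choices of the coordinate for which this accident can be the resampled step. Otherwise it is not a swap, and by \eqref{E_acc} and Lemma \ref{L_haz} it has probability at most $D\zeta n^{o(1)}$. This bound also holds given the two initial graphs, apart from an event that w.v.h.p.\ does not occur.

Given the first run, the expected number of coordinates that change when resampled is at most $t_*+p_0N+|G_0|$, which w.v.h.p.\ is $O(M)$. By the Efron--Stein inequality (with $A=20$), the average of $\Var J(y)$ over $y$ is at most
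\[
CMD^2\big(\zeta^{2/3}+D\zeta n^{o(1)}\big)+o(1)=o(M).\qedhere
\]
\end{proof}

\subsection{Proofs of the main results}

Give each pair a Poisson clock of rate $1$, and let $\Gnp$ consist of the pairs that have rung by time $-\log(1-p)$. The rings after $p_0$ are the arrivals of the plain process, and they are independent of the waiting times between them. Let $P$ be the least $p$ for which $\Gnp$ percolates. Let $P_y$ be the least $p$ for which $|\cl{\Gnp}|\ge y$, where $y$ is as in Proposition \ref{P_var}.

\begin{proof}[Proof of Theorem \ref{T_window}]
By Proposition \ref{P_jump}, with high probability $p_0\le P\le p_0+2t_*/N$. Since $p_c$ is the median of $P$, we get $p_c=(1+O(\theta))p_*$.

Let $\bar p$ satisfy $\E|\cl{\cG_{n,\bar p}}|=y$. Then $1-\bar p/p_*\asymp\zeta^2$, so Proposition \ref{P_sub} applies near $\bar p$, with $\rho\sim\rho_*$. At $p=\bar p+z\sqrt{\rho_*M}/N$, the mean size of the closure is $y+(z+o(1))\rho'\sqrt{\rho_*M}$, and its standard deviation is $(1+o(1))\rho'\sqrt{\rho_*M}$. Hence $N(P_y-\bar p)/\sqrt{\rho_*M}$ is asymptotically standard normal.

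By (E1) and Proposition \ref{P_jump}, with high probability $J(y)$ is the number of arrivals after $P_y$, up to and including the one that causes percolation. By Lemma \ref{L_inv}, Proposition \ref{P_var} applies to the plain process. Since $J(y)\le t_*=o(M)$, these arrivals take clock time
\[
\frac{\E J(y)+o_\P(\sqrt M)}{N}.
\]
The change of variables between clock time and $p$ has derivative $1+o(1)$. So $NP/\sqrt{\rho_*M}$, after subtracting a deterministic sequence, is asymptotically standard normal. We may therefore center at the median, and obtain
\begin{equation}\label{E_clt}
\frac{NP-m_c}{\sqrt{\rho_*M}}\ \xrightarrow{\ \mathrm{d}\ }\ \mathcal N(0,1).
\end{equation}
As $m_c\sim M$ and $\rho_*=(d+1)/d$, this is the theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T_process}]
With high probability $\tau=(1+O(\theta))M$, so the second claim follows from Proposition \ref{P_jump}.

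For the first, note that $P$ is the $\tau$th order statistic of $N$ independent uniform variables, and that $\tau$ is independent of the order statistics. Given $\tau\sim M$, the variable $(NP-\tau)/\sqrt M$ is asymptotically standard normal. By \eqref{E_clt}, for each real $u$,
\[
e^{-u^2/2}\,\E e^{iu(\tau-m_c)/\sqrt M}=\E e^{iu(NP-m_c)/\sqrt M}+o(1)\to e^{-\rho_*u^2/2}.
\]
So $(\tau-m_c)/\sqrt M$ is asymptotically normal with variance $\rho_*-1=1/d$.
\end{proof}

\section{Final remarks}

\subsection{The center of the window}

Our bound $O(n^{-c})$ on $p_c/p_*-1$ is much larger than the relative width $M^{-1/2}$ of the window. We expect the true difference to be larger than this width as well, because witness graphs of small positive excess should shift the threshold. Lemma \ref{L_count} suggests an asymptotic expansion of $p_c/p_*$ in powers of $p_*^{1/(r-2)}$. We have not proved this, and the first correction remains open.

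\subsection{Other templates}

We used the structure of cliques mainly through strict balance, $3$-connectivity and Lemma \ref{L_spread}. It would be interesting to know for which other templates the window is Gaussian and the transition takes one step.

\end{document}
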